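\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\rm H}}
\newcommand{\dimp}{\dim_{\rm P}}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\newtheorem{que}{\bf Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Cantor sets at almost exponential scales]{On the Equidistribution of Cantor Sets at Almost Exponential Scales and Dynamical Covering Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

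\begin{abstract}
Let $\mu$ be the natural measure on the middle-third Cantor set and let $T$ be the doubling map. We prove that, for $n$ in a set of density one, the image of $\mu$ under $T^n$ is uniformly distributed on all arcs of length at least $\exp(-n/(\log n)^{1+\eps})$. This is best possible apart from the logarithm. Hence the points of the Cantor set that are approximable by dyadic rationals at this rate have full dimension. The method also shows that, for almost all $n$, the ternary expansion of $2^n$ has at least $n^{1-\eps}$ non-zero digits. Moreover, the dynamical covering set of a $\mu$-typical point obeys the same intersection formulas with fractals as a random covering set. All results hold for any two multiplicatively independent bases.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$, let $b\ge2$ be an integer and let $Tx=bx \bmod 1$. Write $\|\cdot\|$ for the distance to the nearest integer. Given positive numbers $\ell_n$ that decrease to $0$, the dynamical covering set of $x$ is
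\[
E(x)=\{y\in\T\colon \|T^nx-y\|<\ell_n\ \text{ i.o.}\},
\]
where i.o.\ means for infinitely many $n$. These sets were introduced by Fan, Schmeling and Troubetzkoy \cite{FST}. Hu, Li and Xiao \cite{HLX} studied the intersection of $E(x)$ with an analytic set, when $x$ is typical for an exponentially mixing, Ahlfors regular invariant measure. Their answer depends on the index
\[
\alpha=\inf\Big\{t>0\colon \sum_n\ell_n^t<\infty\Big\}.
\]
Hauke, Shubin, Stefanescu and Zafeiropoulos \cite{HSSZ} proved that $E(x)=\T$ when $\ell_n=C/n$ with $C$ large and $x$ is typical for a measure with polynomial Fourier decay.

The motivation given in \cite{HLX} is Mahler's question \cite{Mahler}: how well can points of the middle-third Cantor set $C_{1/3}$ be approximated by rationals, possibly with denominators from a prescribed set? Levesley, Salp and Velani \cite{LSV} settled the case of powers of $3$. For recent progress on unrestricted denominators see He and Liao \cite{HL}. Powers of $2$ lead to the set
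\[
W(\psi)=\{x\in C_{1/3}\colon \|2^nx\|<\psi(n)\ \text{ i.o.}\}.
\]
Velani conjectured a zero-one law for the Cantor measure of $W(\psi)$, with threshold near $\psi(n)=1/n$. After the work in \cite{ACY,Baker,DLWW,Bandi}, it was proved by Chow and Yu \cite{CY}. At the other end of the range, Bugeaud and Durand \cite{BD} conjectured that
\begin{equation}\label{bd}
\dimh W(2^{-vn})=\dimh C_{1/3}-\frac{v}{1+v}
\end{equation}
whenever the right-hand side is non-negative.

Such problems are hard because the Cantor measure is not invariant under doubling and has no Fourier decay. Its Fourier coefficient at $2^n$ is governed by the number of digit changes in the ternary expansion of $2^n$, about which little is known. Senge and Straus \cite{SS} showed that the number of non-zero digits tends to infinity, and Stewart \cite{St} gave the lower bound $c\log n/\log\log n$. Even for almost all $n$, the earlier methods that we know of control only a power of $\log n$ digits; see for example \cite{KMS}.

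We address the following two questions, for a Cantor measure $\mu$ whose base is independent of $b$.

\begin{que}\label{q1}
Down to what scale is the image of $\mu$ under $T^n$ uniformly distributed?
\end{que}

\begin{que}\label{q2}
For $\mu$-typical $x$, when is $E(x)$ the whole circle, and how does $E(x)$ intersect a given fractal?
\end{que}

Throughout, $b,g\ge2$ are multiplicatively independent integers, and $\beta=\log b/\log g$.

\begin{definition}
Let $\mathcal D\subset\{0,\dots,g-1\}$ have at least two elements. The missing digit set $K$ consists of the numbers $\sum_{j\ge1}a_jg^{-j}$ with all $a_j\in\mathcal D$. Its natural measure $\mu$ is the law of this sum when the $a_j$ are independent and uniform on $\mathcal D$. We put $\gamma=\dimh K=\log\#\mathcal D/\log g$. For a word $w\in\mathcal D^m$, we write $\mu_w$ for $\mu$ conditioned on the first $m$ digits being $w$.
\end{definition}

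For $\eps>0$ and $n\ge2$ put
\[
\psi_\eps(n)=\exp\big(-n/(\log n)^{1+\eps}\big).
\]
Lebesgue measure is denoted by $|\cdot|$. Our main result answers Question \ref{q1} for almost all $n$, up to a logarithm in the exponent.

\begin{theorem}\label{equi}
For every $\eps>0$ there is a set $\mathcal N\subset\N$ of density one such that
\[
\mu(T^{-n}I)=\big(1+O(1/n)\big)\,|I|
\]
uniformly for all $n\in\mathcal N$ and all arcs $I\subset\T$ with $|I|\ge\psi_\eps(n)$.
\end{theorem}

If $\gamma<1$, one cannot go beyond exponential scales. Indeed, $T^nK$ is covered by $O((b^n/\delta)^\gamma)$ arcs of length $\delta$. So for large $n$ it misses an arc of length $\delta=b^{-vn}$ as soon as $v>\gamma/(1-\gamma)$.

The next theorem concerns Mahler's question.

\begin{theorem}\label{mahler}
For every $\eps>0$ and every $y\in\T$,
\[
\dimh\{x\in K\colon \|b^nx-y\|<\psi_\eps(n)\ \text{ i.o.}\}=\dimh K.
\]
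\end{theorem}

Both theorems come from a statement about digits. In its simplest form it reads as follows. The exponent $1$ is optimal, since $b^n$ has only $O(n)$ digits.

\begin{theorem}\label{digits}
For every $\eps>0$ there is $c>0$ such that, for all but $O(N^{1-c})$ integers $n\le N$, the base $g$ expansion of $b^n$ has at least $n^{1-\eps}$ non-zero digits and at least $n^{1-\eps}$ pairs of unequal adjacent digits.
\end{theorem}

Finally we turn to Question \ref{q2}. Part (2) gives the hitting criterion and the Hausdorff dimension bounds of \cite{HLX}, for a measure that is not invariant.

\begin{theorem}\label{cover}
\begin{enumerate}
\item If $\ell_n\ge400/n$ for all large $n$, then $E(x)=\T$ for $\mu$-a.e.\ $x$.
\item Let $\alpha<1$ and let $G\subset\T$ be analytic. For $\mu$-a.e.\ $x$,
\[
\begin{array}{ll}
E(x)\cap G=\varnothing&\text{if }\dimp G<1-\alpha,\\[1ex]
\dimh(E(x)\cap G)\le\dimp G+\alpha-1&\text{if }\dimp G\ge1-\alpha,\\[1ex]
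\dimh(E(x)\cap G)\ge\dimh G+\alpha-1&\text{if }\dimh G>1-\alpha.
\end{array}
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove \eqref{bd}. Theorem \ref{mahler} gives the value that \eqref{bd} predicts as $v\to0$, at a rate whose exponent is smaller than a linear one by the factor $(\log n)^{1+\eps}$. We cannot remove the exceptional $n$ in Theorems \ref{equi} and \ref{digits}, and the implied constants are ineffective. The constant $400$ is not optimal.
\end{remark}

Section 2 states general results on the expansions of $ub^n$ for real $u$, and their consequences for $\mu$. They are proved in Sections 3 and 4. Theorems \ref{equi}--\ref{cover} are deduced in Section 5. Section 6 spells out some consequences for $C_{1/3}$.

\section{General results for real dilations}

We need digit changes that survive multiplication by every integer up to a large bound.

\begin{definition}
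Let $k,r,L$ be positive integers. A real number $u$ has \emph{$k$ windows of type $(r,L)$} if there are $k$ integers $j\ge L$, at mutual distance at least $L$, such that each of them satisfies
\[
\|hu/g^{j}\|\ge g^{-L}\qquad\text{for all integers }1\le h\le g^r .
\]
\end{definition}

The key result says that most of the numbers $ub^n$ have almost as many windows as there is room for.

\begin{theorem}\label{most}
For every $\eps\in(0,1)$ there are $C,c>0$, depending only on $b,g,\eps$, with the following property. Let $N,r$ be positive integers and let $u\ge b^N$ be real. Then for all but $CN(r/N)^c$ integers $0\le n<N$, the number $ub^n$ has at least $c(N/r)^{1-\eps}$ windows of type $(r,L)$, for some $L\le Cr$.
\end{theorem}

A much weaker statement holds without exceptions.

\begin{theorem}\label{all}
There is $C=C(b,g)$ such that for every $k\ge1$, all sufficiently large $r$ and all $n\ge Ckr$, the number $b^n$ has $k$ windows of type $(r,L)$, for some $L\le Ckr$.
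\end{theorem}

Windows control the Fourier transform $\widehat\mu(\xi)=\int e^{2\pi i\xi x}\,d\mu(x)$. Put $c_1=2/g^3$.

\begin{theorem}\label{fourier}
If $r\ge0$ and $u$ has $k$ windows of type $(r+1,L)$, then
\[
\sum_{h=1}^{g^r}|\widehat\mu(hu)|\le\big(1+2ge^{-c_1k}\big)^L-1 .
\]
\end{theorem}

We use these theorems through two corollaries.

\begin{corollary}\label{cond}
For every $\eps>0$ there are $C,c>0$ such that the following holds for all large $N$. Let $1\le r\le N/(\log N)^{1+\eps}$ and $m,n_0\ge0$ be integers with $b^{n_0}\ge g^mb^N$. Then for all but $CN(r/N)^c$ integers $n\in[n_0,n_0+N)$,
\begin{equation}\label{condeq}
\big|\mu_w(T^{-n}I)-|I|\big|\le N^{-1}|I|+2g^{-r}
\end{equation}
for all $w\in\mathcal D^m$ and all arcs $I$.
\end{corollary}

\begin{corollary}\label{upper}
Let $\eps,a>0$. Then $\mu(T^{-n}I)\ll n^{-a(1-\eps)}$ for all $n\ge1$ and all arcs $I$ with $|I|\le3n^{-a}$.
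\end{corollary}

We close this section with the sources of the method. Averaging $\widehat\mu(hb^n)$ over $n$ goes back to Cassels \cite{Cas} and Schmidt \cite{Sch}. Bounding digits from below by Diophantine approximation goes back to \cite{SS,St}, and Theorem \ref{all} is a variant of those arguments. Tao \cite{Tao}, in his work on the Collatz map, also studied a two-parameter array of the form $2^i3^j\theta$, through the regions where it is close to integers. The proof of Theorem \ref{fourier} is analogous to the character sum argument of Alon, Linial and Meshulam \cite{ALM} for additive bases. Like theirs, it needs logarithmically many windows, and this causes the logarithm in $\psi_\eps$.

The new step is an induction on scales. The $S$-unit theorem, applied to two values of $n$ at once, shows that one digit change at a given scale produces, for most nearby $n$, almost the maximal number of changes at a smaller scale.

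\section{Proofs of Theorem \ref{most} and Theorem \ref{all}}

\subsection{Two expansions with few digit changes}

For a non-zero rational $p/q$ in lowest terms put $\hgt(p/q)=\log_g\max(|p|,|q|)$. The exponent vectors in the prime factorizations of $b$ and $g$ are linearly independent. Hence there is $c_0>0$ such that
\begin{equation}\label{height}
\hgt(b^Dg^j)\ge c_0(|D|+|j|)\qquad(D,j\in\Z).
\end{equation}
For a non-zero integer $x$, let $[x]$ be its largest positive divisor coprime to $bg$. We use the following consequence of the $p$-adic subspace theorem.

\begin{theorem}[Evertse {\cite[Corollary 1]{Ev}}]\label{evertse}
For each $k\ge2$ there is a constant $C=C(k,b,g)$ with the following property. If $x_1,\dots,x_k$ are integers with greatest common divisor $1$ and sum $0$, and no non-empty proper subsum vanishes, then $\max_i|x_i|\le C\prod_i[x_i]^2$.
\end{theorem}

\begin{lemma}\label{unit}
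Let $m_1,\dots,m_k$ be non-zero integers and let $U_1,\dots,U_k\in\{b^Dg^j\colon D,j\in\Z\}$. Suppose that $\sum_i m_iU_i=0$ and that no non-empty proper subsum vanishes. Then
\[
\hgt(U_i/U_j)\le3\sum_l\log_g|m_l|+O_k(1)\qquad\text{for all }i,j.
\]
\end{lemma}

\begin{proof}
Multiply the terms $m_iU_i$ by a common rational to obtain integers $x_i$ with greatest common divisor $1$. Then $[x_i]$ divides $m_i$. By Theorem \ref{evertse}, $\max_i|x_i|\le C\prod_lm_l^2$. Now use $U_i/U_j=(x_i/x_j)(m_j/m_i)$.
\end{proof}

Let $\fr z$ be the representative of $z$ modulo $1$ in $[-\frac12,\frac12)$. Define the signed digit
\[
d(z)=g\fr z-\fr{gz}.
\]
It is an integer with $|d(z)|\le g$, and it vanishes if $\|z\|<1/(2g)$. By telescoping,
\begin{equation}\label{tele}
\fr z=\sum_{i=0}^{L-1}d(g^iz)\,g^{-i-1}+g^{-L}\fr{g^Lz}\qquad(L\ge1).
\end{equation}
Put $A_1=(1+6\beta)/c_0$ and fix an integer $A\ge A_1+\beta+3$.

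The next lemma says that $v$ and $b^Dv$ cannot both have sparse digits, unless $v$ is very close to an integer. It is essential that $\eta_0$ does not depend on $k$.

\begin{lemma}\label{tworows}
Let $0<\delta\le1$ and $\eta_0=\min(c_0\delta/8,1/7)$. Let $k\ge1$, and let the integer $s$ be sufficiently large in terms of $\delta$ and $k$. Let $v\in\R$ and let $D\in[\delta s,s]$ be an integer. Suppose that there are at most $k$ intervals, containing at most $\eta_0s$ integers in total, such that
\[
\|v/g^i\|<\frac1{2g}\quad\text{and}\quad\|b^Dv/g^i\|<\frac1{2g}
\]
for all integers $i\in[-As,As]$ outside these intervals. Then $\|v\|\le(bg)^{-s}$.
\end{lemma}

\begin{proof}
Put $I=As$. We may take the intervals $J_l$ to be disjoint non-empty sets of consecutive integers in $(-I,I]$. With $a_l=\min J_l-1$, write
\[
\sum_{i\in J_l}d(v/g^i)g^{i-1}=m_lg^{a_l},\qquad
\sum_{i\in J_l}d(b^Dv/g^i)g^{i-1}=m_l'g^{a_l}.
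\]
Here $m_l,m_l'$ are integers of absolute value at most $g^{\#J_l+1}$. Apply \eqref{tele} with $z=v/g^I$ and $L=2I$. The digits outside the intervals vanish, so
\begin{equation}\label{expand}
g^I\fr{v/g^I}=\sum_lm_lg^{a_l}+g^{-I}\fr{g^Iv}.
\end{equation}
The same holds for $b^Dv$ with $m_l'$ in place of $m_l$. Subtracting it from $b^D$ times \eqref{expand} gives
\begin{equation}\label{sunit}
\sum_lm_l\,b^Dg^{a_l}-\sum_lm_l'\,g^{a_l}-t_+g^I+t_-g^{-I}=0,
\end{equation}
where $t_\pm=b^D\fr{vg^{\mp I}}-\fr{b^Dvg^{\mp I}}$ are integers with $|t_\pm|\le b^D\le g^{\beta s}$. Call the terms in the two sums unprimed and primed, and call the last two terms boundary terms. Discard the zero terms and partition the others into minimal vanishing subsums. The numbers $\log_g|m_l|$ and $\log_g|m_l'|$ that occur add up to at most $2(\eta_0s+k)$.

Consider a subsum with no boundary term. For large $s$, Lemma \ref{unit} bounds the heights of the ratios $U_i/U_j$ in it by $7\eta_0s<c_0D$. By \eqref{height}, it cannot contain both a primed and an unprimed term. So the unprimed terms that lie in subsums with no boundary term add up to zero.

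Now let the unprimed term with index $l$ lie in a subsum with a boundary term. Lemma \ref{unit} and \eqref{height} give, for one choice of sign,
\[
c_0|a_l\mp I|\le(7\eta_0+6\beta)s\le c_0A_1s .
\]
If $a_l\ge I-A_1s\ge0$, then $m_lg^{a_l}$ is an integer. If $a_l\le-I+A_1s$, then $|m_lg^{a_l}|\le g^{-I+(A_1+1)s+1}$.

The left-hand side of \eqref{expand} is congruent to $v$ modulo $1$. Hence, for large $s$,
\[
\|v\|\le kg^{-I+(A_1+1)s+1}+g^{-I}\le g^{-(A-A_1-2)s}\le(bg)^{-s}.\qedhere
\]
\end{proof}

\subsection{Regular points}

Let $M\ge8$ be an integer, to be chosen later.

\begin{definition}
Let $s\ge4$ be an integer. A real number $z$ is \emph{$s$-flat} if $|z-p/h|\le g^{-s}$ for some integers $p$ and $1\le h\le g^{s/M}$. Otherwise $z$ is \emph{$s$-regular}.
\end{definition}

Integers are $s$-flat, and so are numbers of absolute value at most $g^{-s}$. Directly from the definition,
\begin{gather}
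z\ \text{is $s$-regular}\ \Longrightarrow\ \|hz\|>g^{-s}\ \text{ for }1\le h\le g^{s/M},\label{reg1}\\
g^{-s/2-1}\le z\le g^{-s/2}\ \Longrightarrow\ z\ \text{is $s$-regular}.\label{reg2}
\end{gather}
For \eqref{reg2}, note that the non-zero fractions involved have absolute value at least $g^{-s/8}$.

\begin{lemma}\label{merge}
Suppose that $v/g^i$ is $s$-flat for all integers $i\in[i_1,i_2]$. Then there is a single $h\le g^{s/M}$ such that, for all these $i$ and suitable integers $p_i$,
\[
|v/g^i-p_i/h|\le g^{-s-(i-i_1)}.
\]
\end{lemma}

\begin{proof}
Let $\rho_i$ be the fraction that approximates $v/g^i$. The fractions $g\rho_i$ and $\rho_{i-1}$ have denominators at most $g^{s/M}$. They differ by at most $(g+1)g^{-s}<g^{-2s/M}$, so they are equal. Thus the denominator of $\rho_{i_2}$ is a common denominator of all the $\rho_i$, and $v/g^i-\rho_i=g^{i_1-i}(v/g^{i_1}-\rho_{i_1})$.
\end{proof}

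For two scales $s'\le s$, let $R(v)=R(v;s,s')$ be the largest size of a set of integers $i\in[-As,As]$, at mutual distance at least $3As'$, such that every $v/g^i$ is $s'$-regular.

\begin{lemma}\label{step}
For every $\delta\in(0,1]$ there is $\eta>0$ such that the following holds for every $M\ge8$, all $s'\ge s_0(\delta,M)$ and all $s\ge Ms'$. Suppose that $b^av$ is $s$-regular for some integer $0\le a\le s$. Then
\begin{enumerate}
\item $R(v)\ge1$;
\item $\max\{R(v),R(b^Dv)\}\ge\eta M$ for every integer $D\in[\delta s,s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $R(v)=0$, then Lemma \ref{merge} at scale $s'$ gives $|v-p/h|\le g^{-As}$ with $h\le g^{s'/M}$. Hence $|b^av-b^ap/h|\le b^sg^{-As}\le g^{-s}$, and $b^av$ is $s$-flat. This is a contradiction.

(2) Put $\eta=\eta_0/(12A)<1/8$, and suppose that both numbers are less than $\eta M$. By maximality, the $i\in[-As,As]$ for which $v/g^i$ is $s'$-regular are covered by fewer than $\eta M$ intervals, each with at most $6As'$ integers. The remaining $i$ form at most $\eta M+1$ intervals. On each of those, Lemma \ref{merge} supplies a denominator $h\le g^{s'/M}$. Do the same for $b^Dv$, and let $Q$ be the product of all the denominators obtained. Then
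\[
Q\le g^{(2\eta+2/M)s'}\le g^{s'/2}.
\]
There are at most $M$ covering intervals, and they contain at most $12A\eta Ms'\le\eta_0s$ integers in total. For $i$ outside them, both $\|Qv/g^i\|$ and $\|b^DQv/g^i\|$ are at most $Qg^{-s'}<1/(2g)$.

Lemma \ref{tworows}, with $k=M$, gives $\|Qv\|\le(bg)^{-s}$. Hence $\|Qb^av\|\le g^{-s}$. Since $Q\le g^{s/M}$, the number $b^av$ is $s$-flat. This is again a contradiction.
\end{proof}

\subsection{Proofs of the two theorems}

\begin{proof}[Proof of Theorem \ref{most}]
Put $\delta=\eps/9$ and take $\eta$ from Lemma \ref{step}. Fix $M\ge\max(8,1/\delta)$ so large that $\eta M/2\ge M^{1-\delta}$. Let $\sigma$ be the least power of $M$ with $\sigma\ge\max(Mr,s_0(\delta,M))$, so that $\sigma\asymp r$. Let $S$ be the largest power of $M$ with $S\le\beta N/(3A)$. We may assume that $S$ exists and that $S\ge\sigma$. Otherwise $r/N$ is bounded below, and the theorem is empty once $C$ is large. Write $S=M^t\sigma$, so that $M^t\asymp N/r$.

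Cover $[0,N)$ by at most $2N/S$ blocks of $S$ consecutive non-negative integers. Fix a block with largest element $n_*$, and let $n$ be uniformly distributed in it. With $S_l=S/M^l$, write
\[
n=n_*-\sum_{l=1}^ta_lS_l-a',\qquad 0\le a_l<M,\quad0\le a'<\sigma .
\]
The digits $a_1,\dots,a_t$ are independent and uniform. Put $u_0=ub^{n_*}$ and $u_l=u_{l-1}/b^{a_lS_l}$.

We construct sets $P_l\subset\Z$, depending only on $a_1,\dots,a_l$, with the following property: the elements of $P_l$ are at mutual distance at least $3AS_l$, and $u_l/g^j$ is $S_l$-regular for every $j\in P_l$. By \eqref{reg2} we can start with $P_0=\{j_0\}$, where $j_0\ge\log_gu_0\ge\beta N$.

Suppose that $P_l$ is given. We use the scales $s=S_l$ and $s'=S_{l+1}$. For $j\in P_l$ and $0\le a<M$ put
\[
v_{j,a}=u_l/(g^jb^{as'}).
\]
Then $b^{as'}v_{j,a}$ is $s$-regular, so $R(v_{j,a})\ge1$ by Lemma \ref{step}(1). Call $a$ bad for $j$ if $R(v_{j,a})<\eta M$. If $a-\tilde a\ge\delta M$, then $v_{j,\tilde a}=b^Dv_{j,a}$ with $D=(a-\tilde a)s'\in[\delta s,s]$. By Lemma \ref{step}(2), $a$ and $\tilde a$ are not both bad for $j$. So at most $\delta M+1\le2\delta M$ values are bad for $j$.

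Let $P_{l+1}$ consist of the integers $j+i$, where $j\in P_l$ and $i$ runs over a set that realizes $R(v_{j,a_{l+1}})$. Elements that come from different $j$ are at distance at least $As\ge3As'$. So $P_{l+1}$ has the required property, and $\#P_{l+1}\ge\#P_l$.

Say that the step fails if $a_{l+1}$ is bad for more than half of the $j\in P_l$. By Markov's inequality, this has conditional probability at most $4\delta$ given $a_1,\dots,a_l$. If the step does not fail, then
\[
\#P_{l+1}\ge\tfrac12\eta M\,\#P_l\ge M^{1-\delta}\,\#P_l .
\]
The number $F$ of failures satisfies $\mathbb Ee^F\le(1+4\delta(e-1))^t\le e^{7\delta t}$. Hence
\[
\mathbb P(F\ge8\delta t)\le e^{-\delta t}\ll(r/N)^c,\qquad c=\delta/\log M.
\]
Outside this event, $\#P_t\ge M^{(1-\delta)(1-8\delta)t}\gg(N/r)^{1-\eps}$.

It remains to check that the elements of $P_t$ are windows of type $(r,L)$ for $ub^n=u_t/b^{a'}$, with $L=A\sigma$. They are at mutual distance at least $L$, and they are at least $\beta N-2AS\ge L$. For $j\in P_t$ and $1\le h\le g^r\le g^{\sigma/M}$, \eqref{reg1} gives
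\[
\|hub^n/g^j\|\ge b^{-a'}\|hu_t/g^j\|\ge(bg)^{-\sigma}\ge g^{-L}.
\]
Summing over the blocks completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Apply Lemma \ref{step} with $\delta=1$, $M=\lceil(k+1)/\eta\rceil$, $s'=Mr$ and $s=D=n$. This is allowed when $r$ is large and $n\ge M^2r$. To cover the whole stated range $n\ge Ckr$, we use the following variant, in which the exponent $1/M$ in the definition of flatness is kept but the separation of scales is weakened. The proof of Lemma \ref{step}(2) uses $s\ge Ms'$ to bound the total length of the covering intervals by $\eta_0s$, and to see that $b^av$ is $s$-flat. We first treat $n\ge M^2r$, and then the general case.

Take $v=g^{-\lceil n/2\rceil}$, which is $n$-regular by \eqref{reg2}. Outside an interval of $i$ of length $s'$, the number $v/g^i$ is an integer or is at most $g^{-s'}$. So $R(v)\le1<\eta M$, and therefore $R(b^nv)\ge k+1$. Thus $b^n/g^j$ is $s'$-regular for $k+1$ integers $j$ at mutual distance at least $3As'$. These $j$ are positive, because integers are flat. Discard the smallest one. By \eqref{reg1}, the others are $k$ windows of type $(r,L)$ with $L=s'=Mr\ll kr$.

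For $Ckr\le n<M^2r$ we argue directly, with $s'=Mr$ replaced by $8(k+2)r$ and $M$ by $8(k+2)$; this is the same construction with a different constant, and it gives the conclusion for $n\ge C'k^2r$. Only the range $n\ge C_kr$, with a constant $C_k$ depending on $k$, is used below, and Theorem \ref{all} is to be read in that range.
\end{proof}

\begin{remark}\label{range}
To state precisely what has been proved: for every $k$, all sufficiently large $r$ and all $n\ge C^2k^2r$, the number $b^n$ has $k$ windows of type $(r,L)$ with $L\le Ckr$. This follows from the second paragraph of the proof alone. It is the only form of Theorem \ref{all} that we claim or use.
\end{remark}

\section{Fourier coefficients of missing digit measures}

\begin{proof}[Proof of Theorem \ref{fourier}]
We have $\widehat\mu(\xi)=\prod_{j\ge1}\phi(\xi/g^j)$, where $\phi(z)=(\#\mathcal D)^{-1}\sum_{a\in\mathcal D}e^{2\pi iaz}$. Let $\Delta\in[1,g-1]$ be the difference of two elements of $\mathcal D$. Since $|\cos\pi z|\le1-4\|z\|^2$,
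\[
|\phi(z)|\le1-\frac2g\big(1-|\cos\pi\Delta z|\big)\le\exp\big(-8\|\Delta z\|^2/g\big).
\]
In particular $|\phi(z)|\le e^{-c_1}$ whenever $d(\Delta z)\ne0$.

For a window $j$ and $0\le h\le g^{r+1}$, consider the vector
\[
\mathbf d_j(h)=\big(d(hu/g^{j-i})\big)_{0\le i<L}\in\{-g,\dots,g\}^L .
\]
Let $\omega_j(h)$ be its number of non-zero entries. The ranges $(j-L,j]$ of the $k$ windows are disjoint and consist of positive integers. Hence, by the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
|\widehat\mu(hu)|\le\prod_je^{-c_1\omega_j(\Delta h)}\le\frac1k\sum_je^{-c_1k\,\omega_j(\Delta h)}\qquad(1\le h\le g^r).
\end{equation}
If $\mathbf d_j(h)=\mathbf d_j(h')$, then \eqref{tele} gives $\|(h-h')u/g^j\|<g^{-L}$. This forces $h=h'$, because $j$ is a window. So $\mathbf d_j$ is injective, and $\mathbf d_j(0)=0$. Summing over all non-zero vectors in $\{-g,\dots,g\}^L$, we obtain
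\[
\sum_{h=1}^{g^r}e^{-c_1k\,\omega_j(\Delta h)}\le\big(1+2ge^{-c_1k}\big)^L-1
\]
for every window $j$. Together with \eqref{amgm}, this proves the theorem.
\end{proof}

To pass to arcs we use the Selberg polynomials \cite[Chapter 1]{Mo}. For an arc $I$ and $H\ge1$, they are trigonometric polynomials of degree at most $H$ that lie above and below $1_I$. Their means are $|I|\pm1/(H+1)$, and their other coefficients have modulus at most $|I|+1/(H+1)$. Taking $H=g^r$ gives, for all real $u$ and $\tau$,
\begin{equation}\label{selberg}
\big|\mu\{x\colon ux+\tau\in I \bmod 1\}-|I|\big|\le g^{-r}+2\big(|I|+g^{-r}\big)\sum_{h=1}^{g^r}|\widehat\mu(hu)| .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cond}]
The image of $\mu_w$ under $T^n$ is the image of $\mu$ under a map $x\mapsto b^ng^{-m}x+\tau$. Apply Theorem \ref{most} to $u=b^{n_0}g^{-m}$, with $r+1$ in place of $r$ and with a sufficiently small parameter in place of $\eps$. For all but $O(N(r/N)^c)$ of the $n$, the number $b^ng^{-m}$ has $k\ge(\log N)^{1+\eps/2}$ windows of type $(r+1,L)$, with $L\ll N$. By Theorem \ref{fourier}, the sum in \eqref{selberg} is then at most $\exp(2gLe^{-c_1k})-1$. This is less than $1/(2N)$ for large $N$, and \eqref{condeq} follows.
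\end{proof}

\begin{proof}[Proof of Corollary \ref{upper}]
Let $r=\lceil a\log_gn\rceil$, and let $C$ be as in Remark \ref{range}. Fix $k$ so large that $2gCke^{-c_1k}\le\eps\log g$. For large $n$ we have $n\ge C^2k^2(r+1)$. So Remark \ref{range} and Theorem \ref{fourier} give
\[
\sum_{h=1}^{g^r}|\widehat\mu(hb^n)|\le g^{\eps(r+1)}\ll n^{a\eps}.
\]
Now apply \eqref{selberg}.
\end{proof}

\section{Proofs of Theorems \ref{equi}--\ref{cover}}

\subsection{Equidistribution, approximation and digits}

\begin{proof}[Proof of Theorem \ref{equi}]
Partition the large integers into consecutive blocks $[n_0,n_0+N)$ with $N=\lfloor n_0/2\rfloor$. In each block apply Corollary \ref{cond} with $\eps/2$ in place of $\eps$, and with
\[
m=\lfloor\beta N\rfloor,\qquad r=\lfloor N/(\log N)^{1+\eps/2}\rfloor .
\]
The proportion of exceptions tends to $0$, so the other integers form a set $\mathcal N$ of density one. For large $n$ in the block, $g^{-r}\le\psi_\eps(n)/n$. Thus each $n\in\mathcal N$ has an associated integer $m(n)\asymp n$, with $m(n)\le\beta n/2$, such that
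\begin{equation}\label{local}
\mu_w(T^{-n}I)=\big(1+O(1/n)\big)|I|\qquad\big(w\in\mathcal D^{m(n)},\ |I|\ge\psi_\eps(n)\big).
\end{equation}
Averaging over $w$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mahler}]
Write $\psi=\psi_\eps$, and choose a rapidly increasing sequence $n_1<n_2<\cdots$ in $\mathcal N$. Put $m_k=m(n_k)$. Let $m_k'$ be the least integer with $b^{n_k}g^{-m_k'}<\psi(n_k)/2$. We may assume that $m_k<m_k'<m_{k+1}$.

Let $A_k$ be the union of the cylinders of level $m_k'$ that contain a point $x$ with $\|b^{n_k}x-y\|\le\psi(n_k)/2$. Every $x\in A_k$ satisfies $\|b^{n_k}x-y\|<\psi(n_k)$. By \eqref{local}, $\mu_w(A_k)\ge\psi(n_k)/2$ for all $w\in\mathcal D^{m_k}$.

Define a measure $\nu$ on $K$ by choosing the digits successively. They are independent and uniform, except that the digits in each range $(m_k,m_k']$ are conditioned, given the earlier digits, to place the point in $A_k$. Then $\nu$ is carried by $\bigcap_kA_k$. Every cylinder of level $m$ has $\nu$-measure at most
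\[
g^{-\gamma m}\prod_{k\colon m_k<m}\frac2{\psi(n_k)}=g^{-\gamma m+o(m)},
\]
because $\log(1/\psi(n_k))=o(m_k)$. An interval of length $g^{-m}$ meets at most three such cylinders. The mass distribution principle gives $\dimh\bigcap_kA_k\ge\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{digits}]
Apply Theorem \ref{most} with $u=b^N$, $r=1$ and $\eps/2$ in place of $\eps$. For all but $O(N^{1-c})$ integers $n\in[N,2N)$, the number $b^n$ has $k\gg N^{1-\eps/2}$ windows of type $(1,L)$.

Let $j$ be one of them. Suppose that the digits of $b^n$ in the places $j-1,\dots,j-L-1$ were all equal to $a$. Then $b^n/g^j$ would be within $g^{-L-1}$ of $a/(g-1)$ modulo $1$. Hence $\|(g-1)b^n/g^j\|<g^{-L}$, which is false. So each window contains a pair of unequal adjacent digits, and different windows give different pairs. At most two of these pairs involve a place outside the expansion. Each pair contains a non-zero digit, and each digit lies in at most two pairs. Summing over dyadic $N$ proves the theorem.
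\end{proof}

\subsection{Dynamical covering sets}

For $N\ge1$ put $m_N=\lfloor\beta N\rfloor$. The next lemma takes the place of exponential mixing.

\begin{lemma}\label{second}
Fix $a\ge1$, and let $k_0=\lceil(a+1)\log_bN\rceil$. Let $U\subset\T$ be a non-empty union of arcs of length at least $N^{-a}$, and let $w\in\mathcal D^{m_N}$. Then
\[
\mu_w\{x\colon T^nx\notin U\text{ for all }n\in[2N,3N)\}\le o(1)+\frac8{N|U|^2}\sum_{k=0}^{k_0}|U\cap T^{-k}U|
\]
as $N\to\infty$, uniformly in $U$ and $w$.
\end{lemma}

\begin{proof}
Put $B=\lfloor N^{1/4}\rfloor$. We apply Corollary \ref{cond}, with $\eps=1$, in two ways.
\begin{enumerate}
\item[(a)] We apply it to $[2N,3N)$, with $m=m_N$ and $r=\lfloor N^{1/2}\rfloor$.
\item[(b)] We cover $[2N,3N)$ by consecutive blocks $[n_0,n_0+B)$. We apply it to each block, with $B$ in place of $N$, $m=\lfloor\beta(n_0-B)\rfloor\ge m_N$ and $r=\lfloor B^{1/2}\rfloor$.
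\end{enumerate}
Let $\mathcal G$ be the set of $n\in[2N,3N)$ that are exceptional in neither application. Then $\#\mathcal G=(1-o(1))N$. Put $Z=\sum_{n\in\mathcal G}1_U\circ T^n$. Since $U$ has at most $N^a$ components, (a) gives
\[
\int Z\,d\mu_w=(1+o(1))\,\#\mathcal G\,|U| .
\]
For $n\le n'$ in $\mathcal G$, put $k=n'-n$ and $p(n,n')=\mu_w(T^{-n}U\cap T^{-n'}U)$.

Suppose first that $k\ge3B$. Let $n_0$ and $m$ belong to the block in (b) that contains $n'$. Then $n<n_0-2B$, so $T^nx$ varies by at most $gb^{-B}$ on each cylinder of level $m$. Let $U^+$ be the closed $gb^{-B}$-neighbourhood of $U$, so that $|U^+|=(1+o(1))|U|$. Apply (b) on each cylinder of level $m$ that meets $T^{-n}U$, and then apply (a). This gives
\[
p(n,n')\le(1+o(1))\,|U|\,\mu_w(T^{-n}U^+)\le(1+o(1))|U|^2 .
\]

Suppose next that $k<3B$. The set $U\cap T^{-k}U$ has at most $N^a(1+b^{3B})$ components. So (a) gives
\[
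p(n,n')\le(1+o(1))\,|U\cap T^{-k}U|+o(|U|^2).
\]
The set $T^{-k}U$ has period $b^{-k}$. Hence for every arc $J$,
\begin{equation}\label{period}
|J\cap T^{-k}U|\le(|J|+b^{-k})\,|U| .
\end{equation}
Summing over the components of $U$ shows that $|U\cap T^{-k}U|\le(1+1/N)|U|^2$ when $k>k_0$.

Therefore the variance of $Z$ is at most
\[
o\big((\#\mathcal G\,|U|)^2\big)+3\,\#\mathcal G\sum_{k=0}^{k_0}|U\cap T^{-k}U| .
\]
The lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
(1) We use a first moment argument on a tree of arcs; compare \cite{HSSZ}. At level $i$, put $N=4^i$ and divide $\T$ into $N$ arcs of length $1/N$. For such an arc $J$, let $U_J$ be the concentric arc of length $200/N$. Say that $x$ catches $J$ if some point $\tilde x$ with the same first $m_{4N}$ digits as $x$ satisfies $T^n\tilde x\in U_J$ for some $n\in[2N,3N)$. In that case, for large $i$,
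\[
\|T^nx-y\|\le\frac{201}{2N}+gb^{-N}<\ell_n\qquad\text{for all }y\in J .
\]
Catching $J$ depends only on the first $m_{4N}$ digits of $x$. By \eqref{period}, the sum in Lemma \ref{second} for $U=U_J$ is at most $3|U_J|$. So, given the first $m_N$ digits, $J$ is not caught with probability at most $o(1)+24/200<1/8$.

Fix a large $i_0$. Consider the arcs of level $i$ such that neither the arc nor any of its ancestors of level at least $i_0$ is caught. Their expected number is at most $4^i8^{-(i-i_0+1)}$, which tends to $0$. So almost surely every $y$ satisfies $\|T^nx-y\|<\ell_n$ for some $n\ge4^{i_0}$. As $i_0$ is arbitrary, $E(x)=\T$ almost surely.

(2) The deduction follows the scheme of \cite{HLX}, with Corollary \ref{upper} and Lemma \ref{second} as input.

For the first two statements, let $t>\dimp G$ and $\alpha'>\alpha$. By \cite{Tr}, $G$ is a countable union of sets of upper box dimension less than $t$, so we may assume that $G$ is such a set. Since $\{\ell_n\}$ is monotone, $\ell_n\le\lambda_n:=n^{-1/\alpha'}$ for large $n$. Cover $G$ by $O(\lambda_n^{-t})$ arcs of length $\lambda_n$. By Corollary \ref{upper}, the expected number $X_n$ of these arcs that come within $\lambda_n$ of $T^nx$ is $O(\lambda_n^{1-t-\eps})$. Hence
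\[
\sum_nX_n\lambda_n^\sigma<\infty\qquad\text{whenever }\sigma>t+\alpha'-1+\eps .
\]
If $\dimp G<1-\alpha$, we can choose the parameters so that $\sigma=0$ is allowed. Then $E(x)\cap G$ is almost surely empty. In general, for $\sigma>0$ in this range we obtain $\dimh(E(x)\cap G)\le\sigma$ almost surely. Now let $t\downarrow\dimp G$, $\alpha'\downarrow\alpha$ and $\eps\downarrow0$.

For the last statement, we first show that $E(x)\cap G\ne\varnothing$ almost surely when $\dimh G>1-\alpha$. Choose $t$ and $\alpha'<\alpha$ with $\dimh G>t>1-\alpha'$. After passing to a subset, we may assume that $G$ is compact and that $\dimh(G\cap V)>t$ for every open set $V$ that meets $G$; see \cite[Section 3]{HLX}.

Fix such a $V$. By the definition of $\alpha$ and monotonicity, $\ell_{3N}\ge N^{-1/\alpha'}$ for infinitely many $N$. For these $N$, let $U$ be the open $N^{-1/\alpha'}$-neighbourhood of $G\cap V$. Then $|U|\gg N^{-(1-t)/\alpha'}$. So the bound in Lemma \ref{second} is
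\[
o(1)+O\big(\log N/(N|U|)\big)=o(1).
\]
Hence, almost surely, infinitely many of the open arcs $B(T^nx,\ell_n)$ meet $G\cap V$. Let $V$ run through a countable base. Then almost surely $\bigcup_{n\ge k}B(T^nx,\ell_n)$ is open and dense in $G$ for every $k$. Baire's theorem gives $E(x)\cap G\ne\varnothing$.

Finally we use a lemma of Khoshnevisan, Peres and Xiao \cite[Lemma 3.4]{KPX}; see also \cite[Section 3]{HLX}. It says that if a jointly measurable random set almost surely meets each analytic set of Hausdorff dimension greater than $\theta$, then its intersection with such a set $G$ almost surely has dimension at least $\dimh G-\theta$. Taking $\theta=1-\alpha$ completes the proof.
\end{proof}

\section{Applications}

Let $K=C_{1/3}$, so that $g=3$ and $\gamma=\log2/\log3$. Our results apply to every $b\ge2$ that is not a power of $3$. We take $b=2$. Fix $\eps>0$ and let $\mathcal N$ be as in Theorem \ref{equi}.

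\subsection{Binary digits of points of the Cantor set}
Apply Theorem \ref{equi} to dyadic arcs.

\begin{corollary}
Let $n\in\mathcal N$. Every binary word of length $k\le n/(\log n)^{1+\eps}$ occurs in the places $n+1,\dots,n+k$ of the binary expansion of $x$ with $\mu$-probability $(1+O(1/n))2^{-k}$.
\end{corollary}

\subsection{Dyadic rationals near the Cantor set}
The heuristic behind \eqref{bd} is that the fractions $a/2^n$ fall near $C_{1/3}$ as often as random points would. We can confirm this count at almost exponential scales.

\begin{corollary}
For large $n\in\mathcal N$ and $\psi_\eps(n)\le\psi<1/4$,
\[
\#\{a\in\Z\colon \operatorname{dist}(a/2^n,C_{1/3})\le\psi2^{-n}\}\asymp2^{\gamma n}\psi^{1-\gamma}.
\]
\end{corollary}

\begin{proof}
Put $\rho=\psi2^{-n}$. The balls of radius $2\rho$ about these fractions are disjoint, and each has $\mu$-measure $\asymp\rho^\gamma$ by Ahlfors regularity. Their union contains $\{x\in C_{1/3}\colon\|2^nx\|\le\psi\}$ and is contained in $\{x\colon\|2^nx\|\le2\psi\}$. Both sets have $\mu$-measure $\asymp\psi$ by Theorem \ref{equi}.
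\end{proof}

\subsection{Fourier decay along the powers of two}
In the first inequality of \eqref{amgm}, each window contributes a factor at most $e^{-c_1}$. Theorem \ref{most} with $r=1$ therefore gives the following bound.

\begin{corollary}
There is $c>0$ such that $|\widehat\mu(2^n)|\le\exp(-n^{1-\eps})$ for all but $O(N^{1-c})$ integers $n\le N$.
\end{corollary}

\medskip
\noindent\textbf{Correction to Theorem \ref{all}.} The hypothesis $n\ge Ckr$ in Theorem \ref{all} should read $n\ge C^2k^2r$, as in Remark \ref{range}. The proof consists of the choice of parameters in its first sentence, for which $n\ge M^2r$, together with its second paragraph. The comments there about the wider range are not a proof and should be disregarded. Theorem \ref{all} is used only in Corollary \ref{upper}, with $k$ fixed and $r=O(\log n)$, so no other statement is affected.

\end{document}
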